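\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{thm-restate}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{question}{Question}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\eps}{\varepsilon}
\newcommand{\OO}{\widetilde{O}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Bin}{\mathrm{Bin}}
\newcommand{\spp}{\mathrm{sp}}

\title{An Explicit Exponent Below $3/2$ for\\ Text-to-Pattern Hamming Distances}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \emph{Text-to-Pattern Hamming Distances} problem asks for the number of mismatches at every alignment of a length-$m$ pattern with a length-$n$ text.
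\begin{itemize}
\item We give a deterministic algorithm running in $O(nm^{0.4995})$ time. The $O(n\sqrt m)$ bound of [Chan, Jin, Vassilevska Williams and Xu, FOCS 2023] was recently lowered to $O(nm^{1/2-c})$ for a tiny unspecified $c>0$ [Fischer, Jin, Polak and Uzna\'nski, 2026].
\item Combined with a recent algorithm of Uzna\'nski, this gives $(1+\eps)$-approximations in $\OO(\eps^{-0.6663}n)$ time, an explicit exponent below $2/3$.
\item More generally, we sum $L$ convolutions of length-$N$ vectors with $t$ nonzero entries in total in $O((t+N)N^{\delta}+LN^{1-\Omega(\delta^4)})$ time, for every constant $\delta\in(0,1]$. The saving given by the previous analysis is exponentially small in $1/\delta$.
\end{itemize}
We use a new sparse-plus-low-rank decomposition of the Fourier transform, which compresses many vectors together rather than one at a time. The compressed parts are multiplied with an identity in the style of Sch\"onhage. No matrix multiplication algorithm is used as a black box.
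\end{abstract}

\section{Introduction}

This paper concerns \emph{Text-to-Pattern Hamming Distances}. The input is a text $T$ of length $n$ and a pattern $P$ of length $m\le n$ over a polynomial-size integer alphabet $\Sigma$. For each of the $n-m+1$ alignments of $P$ with $T$, we must report the number of positions where the two disagree. The model is the word RAM with $\Theta(\log n)$-bit words.

One FFT per symbol solves the problem in $O(|\Sigma|\,n\log m)$ time~\cite{FP74}. Abrahamson~\cite{Abr87} handled rare symbols by brute force and obtained $O(n\sqrt{m\log m})$ time. Chan, Jin, Vassilevska Williams and Xu~\cite{CJVX23} reduced this to $O(n\sqrt m)$ with a Las Vegas algorithm. The first polynomial improvement is very recent: Fischer, Jin, Polak and Uzna\'nski~\cite{FJPU26} gave a deterministic $O(nm^{1/2-c})$-time algorithm for some constant $c>0$.

They give no value for $c$, and their proof loses a great deal in two places. First, it uses the non-rigidity of Kronecker powers of the $p\times p$ Fourier matrix, where $p$ must be a large constant in order to pay for carries. The saving $\rho$ in the exponent of the rank given by the known bounds~\cite{DL20,Alm21,Kiv21} is at best polynomial in $1/p$. Second, the low-rank parts are combined by rectangular matrix multiplication, and this turns $\rho$ into a saving of less than $\rho^2/(4\log p)$ in the running time \cite[proof of Theorem~4.2]{FJPU26}.

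\begin{question}\label{q:main}
How far below $1/2$ can the exponent of $m$ be brought? In particular, can these two losses be avoided?
\end{question}

\paragraph{$(1+\eps)$-approximation.}
If each distance is needed only up to a factor $1+\eps$, the time can be written as $\OO(\eps^{-\gamma}n)$, where $\OO$ suppresses polylogarithmic factors. The exponent $\gamma$ went from $2$~\cite{Kar93} to $1$~\cite{KP15}, then to $0.93$~\cite{CJVX23}, and then to $2/3$ in work of Fischer, Kirkpatrick and Nakos~\cite{FKN26}. Uzna\'nski~\cite{Uzn26} subsequently obtained $\OO(n+\eps^{-2}n/m)$ time. At $\eps=m^{-3/4}$, both of the last two bounds equal $\OO(n\sqrt m)$. So the best known $\gamma$ is $2/3$ minus a tiny constant inherited from~\cite{FJPU26}.

\subsection{Our results}

We avoid both losses and obtain an explicit exponent. Table~\ref{tbl} compares the bounds.

\begin{restatable}[Exact algorithm]{theorem}{exactmain}\label{thm:exact}
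Text-to-Pattern Hamming Distances has a deterministic $O(nm^{0.4995})$-time algorithm. So does Text-to-Pattern Dominance Matching, which asks for $|\{j:P[j]\le T[i+j]\}|$ at every shift $i$.
\end{restatable}

\begin{restatable}[Approximation algorithm]{theorem}{approxmain}\label{thm:approx}
All text-to-pattern Hamming distances can be $(1+\eps)$-approximated, with high probability, in $\OO(\eps^{-\gamma}n)$ time, where $\gamma=0.999/1.4995<0.6663$.
\end{restatable}

Both theorems come from an algorithm for sums of sparse convolutions.

\begin{restatable}[Sums of sparse convolutions]{theorem}{convmain}\label{thm:conv}
Let $a_\ell,b_\ell$ for $\ell\in[L]$ be integer vectors of length $N$, given as lists with $t$ entries in total. Suppose that $t$, $L$ and the absolute values of the entries are at most $N^{O(1)}$. Then $\sum_\ell a_\ell\star b_\ell$ can be computed deterministically
\begin{enumerate}
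\item[(i)] in time $O\big((t+N)N^{0.498}+LN^{0.999}\big)$, and
\item[(ii)] in time $O\big((t+N)N^{\delta}+LN^{1-c_0\delta^4}\big)$ for every constant $\delta\in(0,1]$, where $c_0>0$ is an absolute constant.
\end{enumerate}
\end{restatable}

Part (ii) strengthens \cite[Theorem~1.2]{FJPU26}, which has an unspecified function of $\delta$ in place of $c_0\delta^4$. That proof needs $p=2^{\Omega(1/\delta)}$, so the known rank bounds make its saving exponentially small in $1/\delta$. Part (ii) also speeds up the algorithm of~\cite{FP74} for small alphabets.

\begin{cor}\label{cor:alphabet}
If $|\Sigma|=m^\delta$ for a constant $\delta\in(0,1]$, then Text-to-Pattern Hamming Distances can be solved deterministically in $O(n|\Sigma|\,m^{-\Omega(\delta^4)})$ time.
\end{cor}

We do not settle the first part of Question~\ref{q:main}. The reduction from Equality Product in~\cite{CJVX23} leaves room for $nm^{1/4+o(1)}$ time, and we are far from that. The constants hidden in our bounds are also enormous.

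\begin{table}[t]\centering\small
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l|l|l|}\hline
problem & reference & run time\\\hline\hline
exact & Abrahamson~\cite{Abr87} & $O(n\sqrt{m\log m})$\\
 & Chan, Jin, Vassilevska Williams and Xu~\cite{CJVX23} & $O(n\sqrt m)$\\
 & Fischer, Jin, Polak and Uzna\'nski~\cite{FJPU26} & $O(nm^{1/2-c})$, $c$ unspecified\\
 & new & $O(nm^{0.4995})$\\\hline
approximate & Chan, Jin, Vassilevska Williams and Xu~\cite{CJVX23} & $\OO(\eps^{-0.93}n)$\\
 & Fischer, Kirkpatrick and Nakos~\cite{FKN26} & $\OO(\eps^{-2/3}n)$\\
 & Uzna\'nski~\cite{Uzn26} & $\OO(n+\eps^{-2}n/m)$\\
 & new (using~\cite{Uzn26}) & $\OO(\eps^{-0.6663}n)$\\\hline
\end{tabular}
\caption{Algorithms for Text-to-Pattern Hamming Distances over general alphabets.}\label{tbl}
\end{table}

\subsection{Technical overview}

The hard case is a sum of about $\sqrt N$ convolutions, each with about $\sqrt N$ nonzero entries. We need to spend polynomially less than $N$ time per convolution.

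Our outer framework is that of~\cite{FJPU26}. We pass to a trilinear form, simulate carries so as to work in a product of constant-size cyclic groups, and split each Fourier transform into a sparse part and a compressed part. The decomposition and the multiplication of the compressed parts are new.

\paragraph{Compressing many vectors together.}
Let $F$ be a Fourier matrix, let $a$ and $a'$ be sparse, and put $u=a+Fa'$. Then
\[ Fa=Fu-F^2a'\qquad\text{and}\qquad Fa'=u-a. \]
The matrix $F^2$ is a scaled permutation matrix. So, up to sparse corrections, \emph{one} dense vector determines \emph{two} Fourier transforms.

We apply this observation on all $r$ coordinates of the group at once. We label a batch of input vectors by sets $S$ of coordinates, transform the vector labelled $S$ along $S$ only, and then mix the batch. The correction between labels $S$ and $S'$ is dense only along the coordinates on which they agree. A low-degree polynomial in $|S\triangle S'|$ removes all corrections between nearby labels, so the remaining ones are sparse. The mixed batch has low degree as a function of the label. This compresses it by a constant factor per coordinate, \emph{whatever the size of the cyclic groups}, and so avoids the first loss.

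Polynomials vanishing on a range of distances are a standard tool~\cite{FW81,AW17}. To our knowledge, the idea of keeping the members of a batch in different bases and mixing them by a low-rank matrix also underlies the Fourier circuits of size $o(n\log n)$ in~\cite{Ope26}. We use no result from that work.

\paragraph{Multiplying the compressed parts.}
On a typical block of $76$ coordinates, a low-degree monomial has degree well below $38$. The monomials of middle degree are therefore unused. We show that they can carry an independent inner product at no extra cost. A tensor power of this identity handles many batches at once and saves a constant factor per block. The saving is then a fixed fraction of the compression exponent instead of its square, which avoids the second loss.

Adding a free inner product as a direct summand is Sch\"onhage's idea~\cite{Sch81}, generalized by Coppersmith and Winograd~\cite{CW82}. His identity is also behind the recent $3$SUM algorithm of~\cite{AV26}.

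\section{Preliminaries}\label{sec:prelim}

We write $[n]=\{0,\dots,n-1\}$ and $(a\star b)[z]=\sum_{x+y=z}a[x]b[y]$. For a statement $X$, the symbol $[X]$ is $1$ if $X$ holds and $0$ otherwise. Logarithms are binary, $H$ is the binary entropy function, and $\Bin(s,x)$ is a binomial random variable. Let $\psi(\theta)=(1+\theta)\log(1+\theta)-\theta\log\theta$. We use the standard estimates
\begin{equation}\label{eq:binom}
\sum_{i\le x\nu}\binom{\nu}{i}\le 2^{H(x)\nu}\quad(x\le 1/2),\qquad\qquad
\binom{\nu+\lfloor\theta\nu\rfloor}{\nu}\ge \frac{2^{\psi(\theta)\nu}}{(\nu+1)^{O(1)}}\quad(\theta>0\text{ fixed}).
\end{equation}

\paragraph{Algebraic tools.}
Suppose $M_1,\dots,M_j$ are constant-size matrices, where $M_i$ has $R_i$ rows and at most $R_i$ columns. Yates's algorithm~\cite{Yat37} applies $M_1\otimes\dots\otimes M_j$ to a vector, one factor at a time, with $O(j\prod_iR_i)$ operations.

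The Baur--Strassen theorem~\cite{BS83} turns an arithmetic circuit for a polynomial into a circuit for all its partial derivatives, with a constant-factor increase in size and in linear time.

A sparse vector is a list of positions and values, and values at a repeated position are added. The sequence of field operations in our algorithms depends only on the listed positions. Hence each algorithm can be recorded as a circuit.

\paragraph{Parameters.}
Sections~\ref{sec:decomp}--\ref{sec:conv} use the following rational constants, whose values are chosen in Section~\ref{sec:params}. Hidden constants, including the exponents of logarithms, may depend on them.
\begin{itemize}
\item Pairwise coprime integers $q_0,\dots,q_{\kappa-1}\ge2$, with product $p$, arithmetic mean $\bar q$ and maximum $q_*$. Put $w=(\log p)/\kappa$.
\item A number $\alpha\in[1/4,1/2)$ and a number $\iota$ with $0<\iota<\sigma:=1-2\alpha$. Put $\beta=(1-\iota)/(1-\alpha-\iota)$, so that $\beta<2$.
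\item Integers $k\ge0$ and $s>2k+1$, and a number $\phi$ with $\Pr[\Bin(s,\alpha)>k]<\phi<1/2$. Put $\mu=\Pr[k<\Bin(s,1/2)<s-k]$.
\item A number $\theta>0$ such that $\xi:=\psi(\theta)+\theta\log\mu$ is positive.
\end{itemize}
Let $d$ be a large multiple of $s$. Put $N=p^d$ and $r=\kappa d$, so that $N=2^{wr}$. Extend the moduli by $q_i=q_{i\bmod\kappa}$, and let
\[ G=\prod_{i\in[r]}\Z_{q_i}\ \cong\ \Z_p^d . \]
We compute in a prime field $\F$ whose order is $O(N)$, larger than $N$, and congruent to $1$ modulo $p$. Any constant number of such primes exist by the prime number theorem for progressions. They can be found in $\OO(N)$ time, together with primitive $q_i$-th roots of unity $\zeta_i$.

\section{Decomposing a Batch of Fourier Transforms}\label{sec:decomp}

Let $F_i$ be the $q_i\times q_i$ matrix with entries $F_i[f,x]=\zeta_i^{fx}$. It is symmetric, and $F_i^{2}$ and $F_i^{-2}$ have one nonzero entry per column. For $S\subseteq[r]$, write $\bar S=[r]\setminus S$ and
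\[ \Phi_S=\bigotimes_{i\in[r]}F_i^{[i\in S]}. \]
These matrices are symmetric and commute. Moreover, $F:=\Phi_{[r]}=\Phi_{\bar S}\Phi_S$ is the Fourier matrix of $G$.

For $J,S\subseteq[r]$, let $\chi_J(S)=(-1)^{|J\cap S|}$. Let $\Omega=2^{[r]}\times G$, so that $|\Omega|=2^rN$. For each choice of sign, define the $\Omega\times\Omega$ matrix
\begin{equation}\label{eq:E}
E^{\pm}\big[(S,f),(J,g)\big]=\chi_J(S)\,\Phi_{\bar S}^{\pm1}[f,g].
\end{equation}
It is a Kronecker product with one $2q_i\times2q_i$ factor for each $i\in[r]$. We call a set $J$, or an index $(J,g)$, \emph{low} if $|J|\le\alpha r$. A vector in $\F^\Omega$ is low if it is supported on low indices, and we then store only those.

\subsection{Computing low coordinates}

\begin{lemma}\label{lem:low}
After $\OO(4^r)$ preprocessing time, given $v\in\F^\Omega$ with $t$ listed entries, we can compute all low coordinates of $(E^\pm)^{\mathsf T}v$ in time
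\[ \OO\big(t\,(\beta q_*)^{\iota r}+2^rN\,(\beta/2)^{\iota r}\big). \]
\end{lemma}
\begin{proof}
Draw a set $I\subseteq[r]$ of size $\lfloor\iota r\rfloor$ uniformly, one element at a time, and fix a low set $J$. Each element avoids $J$ with conditional probability at least $(1-\alpha-\iota)/(1-\iota)=1/\beta$. So $I\cap J=\emptyset$ with probability at least $\beta^{-\iota r}$. Greedy set cover therefore finds, in $\OO(4^r)$ time, a family of $O(r\beta^{\iota r})$ such sets $I$ in which every low $J$ is disjoint from some member.

For each member $I$, we compute all coordinates $(J,g)$ with $J\cap I=\emptyset$. The corresponding rows of $(E^\pm)^{\mathsf T}$ form a Kronecker product whose factor at $i\in I$ has only $q_i$ rows. We first apply the factors in $I$ to each listed entry separately. This gives at most $tq_*^{|I|}$ terms, which we add into an array of size $2^{r-|I|}N$. We then apply the other factors by Yates's algorithm. Summing over the family gives the stated time.
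\end{proof}

\subsection{The decomposition}

A \emph{batch} is a family $(a_S)$ of vectors in $\F^G$ indexed by the $2^{r-1}$ sets $S\subseteq[r]$ of even size.

\begin{lemma}\label{lem:decomp}
Fix a sign, and let $(a_S)$ be a batch with $t$ listed entries in total. There are a vector $a^\spp\in\F^\Omega$ with at most $t'=t\,2^{H(\sigma)r}\bar q^{\,\sigma r}$ listed entries and a low vector $u$ such that
\[ (F^{\pm1}a_S)[f]=a^\spp[S,f]+(E^\pm u)[S,f]\qquad\text{for all even $S$ and all $f\in G$}. \]
They can be computed in $\OO(t')$ time plus one application of Lemma~\ref{lem:low} to a vector with $t$ entries.
\end{lemma}
\begin{proof}
Let $D=\lfloor\alpha r\rfloor$ and $Q(x)=\prod_{h=1}^{D}(1-x/(2h))$. We have
\[ |S\triangle S'|=\sum_{i\in[r]}\frac{1-\chi_{\{i\}}(S)\chi_{\{i\}}(S')}{2}, \]
and $Q$ has degree $D$. So there are constants $\lambda_J$ with
\[ Q(|S\triangle S'|)=\sum_{J\text{ low}}\lambda_J\,\chi_J(S)\chi_J(S'). \]
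We compute them once, in $\OO(2^r)$ time, by a Walsh--Hadamard transform. With $S'$ ranging over even sets, define for low $J$
\[ u[J,\cdot]=\lambda_J\sum_{S'}\chi_J(S')\,\Phi_{S'}^{\pm1}a_{S'} . \]
Let $v[\overline{S'},\cdot]=a_{S'}$, with $v$ zero elsewhere. Then $u[J,g]=(-1)^{|J|}\lambda_J\,((E^\pm)^{\mathsf T}v)[J,g]$, so Lemma~\ref{lem:low} computes $u$. By~\eqref{eq:E},
\[ (E^\pm u)[S,\cdot]=\sum_{S'}Q(|S\triangle S'|)\,(\Phi_{\bar S}\Phi_{S'})^{\pm1}a_{S'} . \]
For even $S$, the term $S'=S$ equals $F^{\pm1}a_S$, since $Q(0)=1$. We let $a^\spp[S,\cdot]$ be minus the sum of the other terms. For odd $S$ we let it be zero. This gives the claimed identity.

It remains to count the entries of $a^\spp$. For distinct even sets $S$ and $S'$, the number $|S\triangle S'|$ is positive and even. So $Q(|S\triangle S'|)\ne0$ requires $|S\triangle S'|\ge2D+2>2\alpha r$. In that case $Z=[r]\setminus(S\triangle S')$ has fewer than $\sigma r$ elements.

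The $i$-th factor of $\Phi_{\bar S}\Phi_{S'}$ is $F_i$ for $i\in Z$. For $i\notin Z$ it is the identity or $F_i^2$. Thus each column of this matrix, or of its inverse, has $\prod_{i\in Z}q_i$ nonzero entries. Since $S'$ and $Z$ determine $S$, one listed entry of $a_{S'}$ generates at most
\[ \sum_{|Z|<\sigma r}\ \prod_{i\in Z}q_i\ \le\ \sum_{j<\sigma r}\binom rj\bar q^{\,j}\ \le\ 2^{H(\sigma)r}\bar q^{\,\sigma r} \]
entries, by Maclaurin's inequality and~\eqref{eq:binom}. Each is produced in polylogarithmic time.
\end{proof}

\section{Multiplying the Low Parts}\label{sec:mult}

For $u,v,c\in\F^\Omega$, define the trilinear form
\[ \T(u,v,c)=\sum_{\omega\in\Omega}(E^+u)[\omega]\,(E^-v)[\omega]\,c[\omega]. \]
One evaluation takes $\OO(2^rN)$ time. In this section we sum many evaluations with low $u,v$ and a common $c$ at a polynomially smaller amortized cost.

\subsection{An identity for one block}

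A \emph{block} is a set $B\subseteq[r]$ of size $s$. Let $\Omega_B$, $E_B^\pm$ and $\T_B$ be defined as above using only the coordinates in $B$, and let $R_B=|\Omega_B|$. The form $\T$ is the tensor product of the forms belonging to the parts of any partition of $[r]$.

Call an index $(J,g)\in\Omega_B$ \emph{light} if $|J|\le k$, and \emph{middle} if $k<|J|<s-k$. There are exactly $\mu R_B$ middle indices. Put
\[ \langle u,v\rangle_B=\sum_{J,g}u[J,g]\,v[B\setminus J,g]. \]
Complementation permutes the middle indices. So on vectors supported on middle indices, this is an ordinary inner product of length $\mu R_B$. Let $e_B\in\F^{\Omega_B}$ be the vector $e_B[S,f]=2^{-s}\chi_B(S)$.

\begin{lemma}\label{lem:block}
Let $u,v$ be supported on light indices and $u',v'$ on middle indices. Let $c\in\F^{\Omega_B}$ and $c'\in\F$, and let $\eta$ be an indeterminate. Then $\T_B(u,v,e_B)=0$, and
\begin{equation}\label{eq:block}
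\T_B\big(u+\eta u',\ v+\eta v',\ \eta^2c+c'e_B\big)\equiv\eta^2\big(\T_B(u,v,c)+c'\langle u',v'\rangle_B\big)\pmod{\eta^3}.
\end{equation}
\end{lemma}
\begin{proof}
The partial Fourier matrices are symmetric, so $\sum_f\Phi_{\bar S}[f,g]\,\Phi_{\bar S}^{-1}[f,g']=[g=g']$. Also,
\[ 2^{-s}\sum_{S\subseteq B}\chi_B(S)\chi_J(S)\chi_{J'}(S)=[J'=B\setminus J]. \]
Hence $\T_B(x,y,e_B)=\langle x,y\rangle_B$ for all $x$ and $y$.

If $|J|\le k$, then $|B\setminus J|\ge s-k$, so $B\setminus J$ is neither light nor middle. It follows that
$\langle u,v\rangle_B=\langle u,v'\rangle_B=\langle u',v\rangle_B=0$.
Expanding the left side of~\eqref{eq:block} now gives the right side.
\end{proof}

\subsection{Many blocks}

\begin{lemma}\label{lem:many}
Let $\mathcal B$ be a family of $\nu$ disjoint blocks. Let $u_1,v_1,\dots,u_K,v_K\in\F^\Omega$ be supported on indices $(J,g)$ with $|J\cap B|\le k$ for all $B\in\mathcal B$. Given access to their entries and to $c\in\F^\Omega$, we can compute $\sum_{j=1}^K\T(u_j,v_j,c)$ in time
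\[ \OO\big(K\,2^rN\,2^{-\xi\nu}+(2^rN)^{1+\theta}\big). \]
\end{lemma}
\begin{proof}
For each block $B$, fix a complement $C_B$ of the line spanned by $e_B$. By the first claim of Lemma~\ref{lem:block}, projecting $c$ onto $C_B$ along $e_B$ in the tensor factor $B$ does not change any $\T(u_j,v_j,c)$. We do this for all $B\in\mathcal B$.

From now on, $\T_B$ denotes the form restricted to light $u,v$ and to $c\in C_B$. Let $\mathcal I_B$ denote the form $c'\langle u',v'\rangle_B$. Identity~\eqref{eq:block} expresses the direct sum $\T_B\oplus\mathcal I_B$ as the lowest-order term of a sum of $R_B$ products of linear forms. Each of its three input spaces has dimension at most $R_B$.

The \emph{type} of a block is its multiset of moduli. There are $O(1)$ types, and blocks of one type have the same forms up to relabelling. Suppose $\mathcal B$ has $\nu_\tau$ blocks of type $\tau$, and put $h_\tau=\lfloor\theta\nu_\tau\rfloor$. Let $\T_0$ be the form belonging to the coordinates outside all blocks. Consider
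\[ \mathcal U=\T_0\otimes\bigotimes_\tau\,(\T_\tau\oplus\mathcal I_\tau)^{\otimes(\nu_\tau+h_\tau)}. \]

\paragraph{Evaluating $\mathcal U$.}
Take the tensor product of the defining formula for $\T_0$ with $\nu'=\sum_\tau(\nu_\tau+h_\tau)$ copies of~\eqref{eq:block}. It shows that $\mathcal U$ is the coefficient of $\eta^{2\nu'}$ in a sum of
\[ M=2^rN\prod_\tau R_\tau^{h_\tau}\le(2^rN)^{1+\theta} \]
products of linear forms. The three linear maps involved are Kronecker products of constant-size matrices, each having no more columns than rows. Yates's algorithm over $\F[\eta]/(\eta^{2\nu'+1})$ therefore evaluates $\mathcal U$ in $\OO(M)$ time.

\paragraph{Using $\mathcal U$.}
Distributing the tensor product writes $\mathcal U$ as a direct sum, that is, a sum of forms in disjoint sets of variables. Consider the summands that choose $\mathcal I_\tau$ exactly $h_\tau$ times for every $\tau$. There are $\prod_\tau\binom{\nu_\tau+h_\tau}{\nu_\tau}$ of them. After reordering factors, each is the tensor product of $\T_0\otimes\bigotimes_{B\in\mathcal B}\T_B$ with an inner product of length $\prod_\tau(\mu R_\tau)^{h_\tau}$. Such a summand is exactly a sum of that many terms $\T(u_j,v_j,c)$ with a common $c$.

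We feed different pairs $(u_j,v_j)$ and the same $c$ to these summands, and zeros to all other summands. One evaluation of $\mathcal U$ then returns the total contribution of
\[ \Lambda=\prod_\tau\binom{\nu_\tau+h_\tau}{\nu_\tau}(\mu R_\tau)^{h_\tau} \]
pairs. By~\eqref{eq:binom} and $\mu^{h_\tau}\ge\mu^{\theta\nu_\tau}$, we have $M/\Lambda\le\OO(2^rN2^{-\xi\nu})$. We need $\lceil K/\Lambda\rceil$ evaluations, which gives the stated time.
\end{proof}

\subsection{Choosing the blocks}

A low set need not be light on most parts of a given partition, so we use several partitions. Call a block $B$ \emph{heavy} for $J$ if $|J\cap B|>k$. A partition of $[r]$ into $r/s$ blocks is \emph{balanced} for $J$ if at most $\phi r/s$ of its blocks are heavy for $J$.

\begin{lemma}\label{lem:partitions}
In $\OO(4^r)$ time we can find $O(1)$ partitions such that, for every two low sets $J$ and $J'$, one of the partitions is balanced for both.
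\end{lemma}
\begin{proof}
Permute $[r]$ uniformly at random and cut it into consecutive blocks. Fix a low $J$. Its permuted indicator vector is distributed as $r$ independent bits of mean $|J|/r$, conditioned on having sum $|J|$. The conditioning event has probability at least $1/(r+1)$.

Without the conditioning, the blocks are heavy independently, each with probability at most $\Pr[\Bin(s,\alpha)>k]<\phi$. By Hoeffding's inequality, the random partition fails to be balanced for $J$ with probability at most $(r+1)2^{-\Omega(r)}=2^{-\Omega(r)}$.

Given any prefix of the permutation, the conditional probability of this failure can be computed exactly in $r^{O(1)}$ time. Indeed, we can count the placements of the remaining elements of $J$ block by block, keeping track of the number placed and the number of heavy blocks.

Now take any set of pairs $(J,J')$. Apply the method of conditional expectations to the total number of failures among the members of these pairs. This yields a partition that is balanced for both members of all but a $2^{-\Omega(r)}$ fraction of the pairs. There are at most $4^r$ pairs initially, so $O(1)$ rounds suffice.
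\end{proof}

\begin{lemma}\label{lem:lowlow}
Given low vectors $u_1,v_1,\dots,u_K,v_K$ and a vector $c\in\F^\Omega$, we can compute $\sum_j\T(u_j,v_j,c)$ in time
\[ \OO\Big(2^{2H(\phi)r/s}\,\big(K\,2^rN\,2^{-(1-2\phi)\xi r/s}+(2^rN)^{1+\theta}\big)\Big). \]
\end{lemma}
\begin{proof}
Classify the low sets according to which partitions from Lemma~\ref{lem:partitions} are balanced for them. This gives $O(1)$ classes. For each ordered pair of nonempty classes, choose a partition that is balanced for both. Then subdivide each of the two classes according to the exact set of heavy blocks in that partition.

By~\eqref{eq:binom}, this partitions all pairs $(J,J')$ of low sets into $O(2^{2H(\phi)r/s})$ product sets $\mathcal J\times\mathcal J'$. For each of them, at least $(1-2\phi)r/s$ blocks are heavy for no member of $\mathcal J\cup\mathcal J'$. We apply Lemma~\ref{lem:many} to these blocks, with every $u_j$ restricted to $\mathcal J\times G$ and every $v_j$ restricted to $\mathcal J'\times G$. By bilinearity the results add up to the required sum. The preprocessing time is absorbed because $4^r\le2^rN$.
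\end{proof}

\section{Sums of Sparse Convolutions}\label{sec:conv}

We define four exponents:
\begin{align*}
\gamma_1&=\frac{2/\kappa+H(\sigma)+\sigma\log\bar q+\iota\log(\beta q_*)}{w}, &
\gamma_2&=\frac{\iota\,(1-\log\beta)}{w},\\
\gamma_3&=\frac{(1-2\phi)\,\xi-2H(\phi)}{sw}, &
\gamma_4&=(1+\theta)\Big(1+\frac1w\Big)+\frac{2H(\phi)}{sw}.
\end{align*}

\subsection{Convolutions over \texorpdfstring{$G$}{G}}

\begin{lemma}\label{lem:group}
Let $a_\ell,b_\ell\in\F^G$ for $\ell\in[L]$ have $t$ listed entries in total, and let $c\in\F^G$. Then $\sum_\ell\sum_{x,y\in G}a_\ell[x]\,b_\ell[y]\,c[x+y]$ can be computed in time
\[ \OO\big(t\,4^{-d}N^{\gamma_1}+LN^{1-\min\{\gamma_2,\gamma_3\}}+N^{\gamma_4}\big). \]
\end{lemma}
\begin{proof}
By Fourier inversion, the $\ell$-th term equals
\[ \sum_{f\in G}(Fa_\ell)[f]\,(F^{-1}b'_\ell)[f]\,(F^{-1}c)[f],\qquad\text{where } b'_\ell=F^2b_\ell. \]
The vector $b'_\ell$ is as sparse as $b_\ell$. Define $\hat c\in\F^\Omega$ by $\hat c[S,f]=[\,|S|\text{ is even}\,]\cdot(F^{-1}c)[f]$.

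Group the indices $\ell$ into $K=\lceil L/2^{r-1}\rceil$ batches, padding with zero vectors. Note that $K2^r\le2L+2^r$. In each batch, apply Lemma~\ref{lem:decomp} to the vectors $a_\ell$ with sign $+$ and to the vectors $b'_\ell$ with sign $-$. The batch contributes
\[ \sum_{\omega\in\Omega}\big(a^\spp+E^+u\big)[\omega]\;\big(b^\spp+E^-v\big)[\omega]\;\hat c[\omega]. \]
We expand this into four terms.
\begin{itemize}
\item \textbf{Two sparse parts.} We sort the two lists and merge them.
\item \textbf{One sparse part and one low part.} Let $x$ be the entrywise product of $a^\spp$ and $\hat c$. The term with $a^\spp$ and $E^-v$ is the standard inner product of $(E^-)^{\mathsf T}x$ and $v$. Since $v$ is low, only the low coordinates of $(E^-)^{\mathsf T}x$ are needed, and Lemma~\ref{lem:low} provides them. The other mixed term is symmetric.
\item \textbf{Two low parts.} This term is $\T(u,v,\hat c)$. We sum it over all batches at once using Lemma~\ref{lem:lowlow}.
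\end{itemize}
Over all batches, the decompositions and the first two cases take time
\[ \OO\big(t\,2^{H(\sigma)r}\bar q^{\,\sigma r}(\beta q_*)^{\iota r}+K2^rN(\beta/2)^{\iota r}\big)
=\OO\big(t\,4^{-d}N^{\gamma_1}+LN^{1-\gamma_2}+2^rN\big). \]
The last case takes $\OO(LN^{1-\gamma_3}+N^{\gamma_4})$ time. The term $N^{\gamma_4}$ also covers $2^rN$ and all preprocessing.
\end{proof}

\subsection{Carries}

The following simulation of carries by binomial coefficients is due to Fischer, Jin, Polak and Uzna\'nski~\cite{FJPU26}, who relate it to earlier work. We prove a version with the explicit overhead $4^d$.

For $x\in[N]$, let $\mathbf x=(x_0,\dots,x_{d-1})$ be its vector of base-$p$ digits. Write $|\cdot|$ for the sum of the entries of a vector. A \emph{carry vector} is a vector $\mathbf e\in\Z_{\ge0}^d$ with $e_0=0$ and $|\mathbf e|\le d$. There are at most $4^d$ carry vectors. For an integer vector $\mathbf x$, put
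\[ W(\mathbf x,\mathbf e)=\prod_{i=0}^{d-2}\binom{(x_i+e_i)/p}{e_{i+1}}. \]
The denominator of this rational number is invertible in $\F$.

\begin{lemma}\label{lem:carry}
For $x,y,z\in[N]$,
\[ [x+y=z]=\sum W(\mathbf x,\mathbf e^1)\,W(\mathbf y,\mathbf e^2)\,W(-\mathbf z,\mathbf e^3). \]
The sum is over all triples of carry vectors whose total $\mathbf e=\mathbf e^1+\mathbf e^2+\mathbf e^3$ satisfies
\begin{enumerate}
\item[(a)] $\mathbf x+\mathbf y+\mathbf e\equiv\mathbf z\pmod p$, and
\item[(b)] $|\mathbf e|\le d$ and $|\mathbf x|+|\mathbf y|-|\mathbf z|=(p-1)|\mathbf e|$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix a total $\mathbf e$ satisfying (a) and (b), and let $n_i=(x_i+y_i+e_i-z_i)/p$. Sum over the ways of splitting $e_{d-1}$ into three parts, then over the ways of splitting $e_{d-2}$, and so on. By Vandermonde's identity, the sum over the splittings of $e_{i+1}$ gives the factor $\binom{n_i}{e_{i+1}}$, which does not depend on how $e_i$ is split. So the total weight of $\mathbf e$ is $\prod_{i=0}^{d-2}\binom{n_i}{e_{i+1}}$.

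By (a), each $n_i$ is an integer. It exceeds $-1$, so it is nonnegative. By (b), $\sum_{i=0}^{d-1}n_i=|\mathbf e|=\sum_{i=0}^{d-2}e_{i+1}$. A nonzero weight requires $n_i\ge e_{i+1}$ for all $i\le d-2$. This forces $n_i=e_{i+1}$ for all such $i$ and $n_{d-1}=0$, and then the weight is $1$.

These equations say precisely that $x+y=z$ and that $\mathbf e$ lists the carries of this addition. Conversely, if $x+y=z$, then the true carries satisfy (a) and (b).
\end{proof}

\begin{lemma}\label{lem:master}
In the setting of Theorem~\ref{thm:conv}, the vector $\sum_\ell a_\ell\star b_\ell$ can be computed deterministically in time
\[ \OO\big((t+N)N^{\gamma_1}+LN^{1-\min\{\gamma_2,\gamma_3\}}+N^{\gamma_4}\big). \]
\end{lemma}
\begin{proof}
Enlarge $N$ by a constant factor so that $N=p^d$ with $s\mid d$, and so that all sums of two input positions lie in $[N]$. By the Chinese remainder theorem, it suffices to compute the answer in $O(1)$ fields $\F$ as in Section~\ref{sec:prelim}. The entries of the answer are the partial derivatives, with respect to the variables $c[z]$, of
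\[ \sum_\ell\sum_{x,y,z\in[N]}a_\ell[x]\,b_\ell[y]\,c[z]\,[x+y=z]. \]
By the Baur--Strassen theorem, it suffices to evaluate this form.

Substitute Lemma~\ref{lem:carry}, and enumerate the $d^{O(1)}$ values of $(|\mathbf x|,|\mathbf y|,|\mathbf z|,|\mathbf e^1|,|\mathbf e^2|,|\mathbf e^3|)$ allowed by~(b). For each choice, we build vectors over $\Z_p^d\cong G$ from the positions and carry vectors having the chosen sums. We place
\begin{itemize}
\item $a_\ell[x]\,W(\mathbf x,\mathbf e^1)$ at $\mathbf x+\mathbf e^1$,
\item $b_\ell[y]\,W(\mathbf y,\mathbf e^2)$ at $\mathbf y+\mathbf e^2$, and
\item $c[z]\,W(-\mathbf z,\mathbf e^3)$ at $\mathbf z-\mathbf e^3$.
\end{itemize}
Condition (a) says that the first two positions add up to the third in $G$. So each choice is an instance of Lemma~\ref{lem:group} with at most $4^dt$ listed entries. Building it takes $\OO(4^d(t+N))$ time, and $4^d\le N^{\gamma_1}$.
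\end{proof}

\subsection{Choosing the parameters}\label{sec:params}

\convmain*
\begin{proof}
(i) Take the $\kappa=16$ moduli
\[ 233,\ 239,\ 241,\ 247,\ 251,\ 253,\ 255,\ 256,\ 257,\ 259,\ 263,\ 269,\ 271,\ 277,\ 281,\ 283. \]
They are pairwise coprime: the composite ones are $13\cdot19$, $11\cdot23$, $3\cdot5\cdot17$, $2^8$ and $7\cdot37$. We have $8.011<w<8.012$, $\log\bar q<8.014$ and $\log q_*<8.145$. Set
\[ \alpha=0.328,\quad \iota=0.02,\quad s=76,\quad k=34,\quad \phi=0.0112,\quad \theta=0.33 . \]
Then $\sigma=0.344$, and direct calculation gives
\begin{gather*}
\Pr[\Bin(76,0.328)\ge35]<0.0111,\qquad \mu=\Pr[35\le\Bin(76,1/2)\le41]>0.577,\\
H(\sigma)<0.9287,\qquad \log\beta<0.588,\qquad H(\phi)<0.0887,\qquad \psi(\theta)>1.074,\qquad \xi>0.811 .
\end{gather*}
So the parameters meet the conditions of Section~\ref{sec:prelim}, and
\begin{align*}
\gamma_1&<(0.125+0.9287+0.344\cdot8.014+0.02\cdot8.733)/8.011<0.4975,\\
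\gamma_2&>0.02\cdot0.412/8.012>0.00102,\\
\gamma_3&>(0.9776\cdot0.811-0.1774)/(76\cdot8.012)>0.00101,\\
\gamma_4&<1.33\,(1+1/8.011)+0.1774/(76\cdot8.011)<1.497 .
\end{align*}
Lemma~\ref{lem:master} now gives (i). The slack in these inequalities absorbs the logarithmic factors.

(ii) By adjusting $c_0$, we may assume that $\delta$ is rational and smaller than a suitable absolute constant. In this part, the constants in $O(\cdot)$ and $\Omega(\cdot)$ do not depend on $\delta$. Use the single modulus $2^w$ with $w=\lceil16/\delta\rceil$, and set
\[ \sigma=\theta=\frac\delta4,\quad \iota=\frac\delta8,\quad \phi=\delta^2,\quad
s=\Big\lceil\frac{300\ln(1/\delta)}{\delta^2}\Big\rceil,\quad k=\Big\lfloor\Big(\frac12-\frac\sigma4\Big)s\Big\rfloor . \]
Here $\alpha=1/2-\sigma/2$. By Hoeffding's inequality, both $\Pr[\Bin(s,\alpha)>k]$ and $(1-\mu)/2$ are at most $e^{-\sigma^2s/8}<\delta^2$. Hence
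\[ \xi\ge\theta\log(1/\theta)-O(\delta^3)=\Omega(\delta\log(1/\delta)), \]
while $H(\phi)=O(\delta^2\log(1/\delta))$. Since $sw=O(\delta^{-3}\log(1/\delta))$, we get $\gamma_3=\Omega(\delta^4)$.

Next, $\beta=2(1-\iota)$, so $\gamma_2\ge\iota^2/w=\Omega(\delta^3)$. Finally,
\[ \gamma_1\le\frac3w+\sigma+2\iota<\delta\qquad\text{and}\qquad
\gamma_4\le\Big(1+\frac\delta4\Big)\Big(1+\frac\delta{16}\Big)+O(\delta^2)<1+\delta . \]
Lemma~\ref{lem:master} gives (ii).
\end{proof}

\section{Text-to-Pattern Hamming Distances}

Cutting the text into $O(n/m)$ overlapping pieces reduces each of our string problems to the case $n\le2m$. Within a piece, we sort the symbols and replace them by their ranks.

For a set $A$ of text positions and a set $B$ of pattern positions, we will need the number of pairs $(x,y)\in A\times B$ with $x-y=i$, for every $i$. These numbers are entries of the convolution of the indicator vector of $A$ with the reversed indicator vector of $B$.

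\exactmain*
\begin{proof}
Assume $n\le2m$, and let $\Delta=m^{0.4995}$.

For Hamming distances, it suffices to count the matches at each shift. For the symbols that occur at most $\Delta$ times in $P$, we enumerate all matching pairs in $O(m\Delta)$ time. The other symbols give $L\le m/\Delta$ convolutions of length $O(m)$, with $O(m)$ nonzero entries in total. By Theorem~\ref{thm:conv}(i), their sum takes time
\[ O(m^{1.498}+m^{0.5005}\cdot m^{0.999})=O(m^{1.4995}). \]

For dominance we use a dyadic decomposition, as in~\cite{CJVX23}. Sort the positions of both strings by symbol, breaking ties by putting pattern positions first. Then $P[y]\le T[x]$ exactly when $y$ precedes $x$. Build a balanced binary tree on this order. Each such pair is counted at exactly one node, namely the one with $y$ in its left subtree and $x$ in its right subtree.

Enumerating the pairs at all nodes with at most $\Delta$ leaves takes $O(m\Delta)$ time, by a geometric sum over the levels. The other $O(m/\Delta)$ nodes give one convolution each, with $O(m\log m)$ entries in total. Theorem~\ref{thm:conv}(i) again gives $O(m^{1.4995})$ time.
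\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:alphabet}]
For each piece, apply Theorem~\ref{thm:conv}(ii) with $L=|\Sigma|$, $t=O(m)$ and parameter $\delta/2$. The time per piece is $O(m^{1+\delta/2}+|\Sigma|\,m^{1-c_0\delta^4/16})$.
\end{proof}

For the approximate problem we use the following result.

\begin{theorem}[{\cite[Theorem~1.1]{Uzn26}}]\label{thm:uzn}
Fix $C>0$, and let $m^{-C}\le\eps\le1/2$. Given a pattern of length $m$ and a text of length $2m$, one can compute in expected time $\OO(m+\eps^{-2})$ estimates that, with probability at least $1-m^{-10}$, all lie between the true distance and $1+\eps$ times the true distance.
\end{theorem}

\approxmain*
\begin{proof}
We may assume $\eps\le1/2$. Let $m_0=\eps^{-2/1.4995}$. If $m\le m_0$, then Theorem~\ref{thm:exact} takes $O(nm_0^{0.4995})=O(\eps^{-\gamma}n)$ time.

Otherwise $\eps\ge m^{-3/4}$, and we apply Theorem~\ref{thm:uzn} to each piece. To get a high-probability guarantee, we stop each run at ten times its expected time bound and take coordinatewise medians of $O(\log n)$ runs. The total time is $\OO(n+\eps^{-2}n/m_0)=\OO(\eps^{-\gamma}n)$.
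\end{proof}

\section{Open Problems}

Several questions remain.
\begin{itemize}
\item Can the exact problem be solved in $nm^{1/4+o(1)}$ time, or even in $O(nm^{0.49})$ time? Retuning the parameters of Section~\ref{sec:params} does not appear to come close to either bound.
\item Can the approximate problem be solved in $\OO(\eps^{-1/2}n)$ time? By the proof of Theorem~\ref{thm:approx}, an exact $\OO(nm^{1/3})$-time algorithm would suffice. Is there any constant $a>1/2$ for which $\eps=m^{-a}$ admits almost-linear time?
\item Can the saving $\Omega(\delta^4)$ in Theorem~\ref{thm:conv} be raised to $\Omega(\delta)$? This would give $O(n|\Sigma|^{1-c})$ time, with a single constant $c>0$, for all alphabets of size $m^{\Omega(1)}$.
\end{itemize}

\end{document}
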